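\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\BG}{\overline{\mathrm B\Gamma}}
\newcommand{\bG}{\overline{\mathrm BG}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\gv}{\mathrm{gv}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\sC}{\mathsf C}
\newcommand{\sH}{\mathsf H}
\newcommand{\sK}{\mathsf K}
\newcommand{\sR}{\mathsf R}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{The first nonzero homotopy group of Haefliger's classifying space}
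\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the homotopy groups of the classifying space for smooth, normally framed foliations of codimension $n\geq2$ through degree $2n+1$. They vanish below that degree, as Haefliger and Thurston conjectured. In degree $2n+1$ the secondary characteristic classes are a complete set of invariants: they identify the homotopy group with $\R^{p(n+1)-1}$, where $p$ is the partition function. It follows that on manifolds of dimension $2n+2$, Bott's obstruction is the only obstruction to deforming a plane field of codimension $n$ to a foliation.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma_n$ be the \'etale groupoid of germs of $C^\infty$ local diffeomorphisms of $\R^n$. The space $\mathrm B\Gamma_n$ classifies Haefliger structures of codimension $n$, and the normal bundle defines a map
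\[
\nu\colon \mathrm B\Gamma_n\to \mathrm{BGL}_n(\R).
\]
We write $\BG_n$ for its homotopy fiber. Through the h-principles of \cite{Ha71,Th74b}, the homotopy groups of $\BG_n$ govern the existence and the classification of foliations. Haefliger \cite{Ha71} showed that this space is $n$-connected. Thurston \cite{Th74a} gained one more degree from the simplicity of diffeomorphism groups. Both expected much more.

\begin{conj}[Haefliger--Thurston]
The space $\BG_n$ is $2n$-connected.
\end{conj}

The analogous spaces for $C^0$ and $C^1$ foliations are contractible \cite{Ma71,Ts89}, and Nariman \cite{Na22} proved the piecewise linear analogue in codimension two.

In the smooth case the range $2n$ cannot be improved. Let $W_n$ be the Lie algebra of formal vector fields on $\R^n$. Its continuous cohomology begins in degree $2n+1$. There it has a basis indexed by the monomials of weight $n+1$ in $c_1,\dots,c_n$, so its dimension is $p(n+1)-1$. The corresponding secondary classes \cite{BH}, of which the Godbillon--Vey class is one, define a homomorphism
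\[
\gv\colon \pi_{2n+1}(\BG_n)\to H_{2n+1}(W_n)\cong\R^{p(n+1)-1}.
\]
Work of Thurston, Rasmussen \cite{Ra}, Heitsch \cite{He} and Hurder \cite{Hu} on the variation of these classes shows that the image is large. Such results bound $\pi_{2n+1}(\BG_n)$ from below. Our main theorem determines it.

\begin{thm}\label{main}
Let $n\geq2$. The space $\BG_n$ is $2n$-connected, and
\[
\gv\colon \pi_{2n+1}(\BG_n)\to\R^{p(n+1)-1}
\]
is an isomorphism.
\end{thm}

Our method does not apply to $n=1$, and it does not compute the higher homotopy groups.

\subsection{Applications}
Throughout, $n\geq2$. By Bott's theorem, the real Pontryagin ring of the normal bundle of a foliation vanishes above degree $2n$. In the first dimension where this is a restriction, it is the only one.

\begin{cor}\label{plane}
A plane field of codimension $n$ on a manifold of dimension at most $2n+2$ is homotopic to the tangent field of a smooth foliation if and only if all real Pontryagin monomials of degree $2n+2$ of its normal bundle vanish. For even $n$ there is no condition.
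\end{cor}

One dimension lower we obtain a classification.

\begin{cor}\label{conc}
On a complex $X$ of dimension $2n+1$, the secondary classes give a bijection from concordance classes of framed Haefliger structures of codimension $n$ to $H^{2n+1}(X;\R)^{p(n+1)-1}$.
\end{cor}

The last application concerns diffeomorphism groups made discrete. Let $\overline{\mathrm{BDiff}}(M)$ be the homotopy fiber of $\mathrm{BDiff}^\delta(M)\to\mathrm{BDiff}(M)$.

\begin{cor}\label{diff}
Let $M$ be a closed connected $n$-manifold.
\begin{enumerate}
\item The reduced integral homology of $\overline{\mathrm{BDiff}}(M)$ vanishes through degree $n$. In degree $n+1$ it is $\R^{p(n+1)-1}$ if $M$ is orientable, and zero otherwise.
\item A smooth $M$-bundle over a closed manifold of dimension at most $n+2$ is bordant to a flat one, provided the real Pontryagin monomials of degree $2n+2$ of its vertical tangent bundle vanish.
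\end{enumerate}
\end{cor}

For $n=2$, part (2) shows that $\kappa_2$ is nonzero for flat surface bundles of large genus, and hence that $e^3\neq0$ rationally for co-oriented foliations of codimension two. Both questions are recorded in \cite{Na22}; the first is due to Kotschick and Morita \cite{KM}.

\subsection*{Method and earlier ideas}
We compare the homology of $\Diff_c(\R^n)$ with that of its Lie algebra. A cycle with trivial Lie algebra class is homologous to a sequence of cycles whose simplices cancel in pairs, up to rapidly decreasing errors. We replace these by cycles whose simplices converge rapidly to the identity, and then apply an infinite repetition. The replacement rests on the fact that $n-1$ plane waves in $\R^n$ are invariant under a common line of translations. In degree $n+1$ one obstruction survives this argument, and we remove it separately.

Infinite repetition and rolling up are due to Mather \cite{Ma71,Ma74}. They were used with smooth estimates by Sergeraert \cite{Se} and Tsuboi \cite{Ts81}. Our use of them was suggested by the small stabilizations of Abadie and Corti\~nas \cite{AC}. Defining sums by inverting $1-\mathrm{shift}$, and presenting $\R$ by integer power series, are borrowed from the condensed mathematics of Clausen and Scholze \cite{CS}. Proposition \ref{lazard} is a quantitative relative of the theorems of Nomizu \cite{No} and Lazard \cite{La}. The use of waves recalls Anders\'en--Lempert theory \cite{AL}, and Proposition \ref{newton} is a Nash--Moser iteration.

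\section{Smooth foliations up to the critical degree}

Let $G=\Diff_c(\R^n)$. A simplex of $\bG$ is a flat $1$-form on $\Delta^q$ with values in compactly supported vector fields. By the Mather--Thurston theorem \cite{Th74a,Ma11}, the map $\bG\to\Omega^n\BG_n$ is a homology isomorphism. As $\BG_n$ is $(n+1)$-connected, Theorem \ref{main} is equivalent to the following.

\begin{thm}\label{group}
We have $H_k(\bG;\Z)=0$ for $0<k\leq n$, and $\gv\colon H_{n+1}(\bG;\Z)\to H_{2n+1}(W_n)$ is an isomorphism.
\end{thm}

A bar simplex $[g_1|\cdots|g_q]$ with entries near the identity defines a \emph{straight} simplex of $\bG$, by taking convex combinations of its homogeneous vertices. Convex combinations commute with composition on the right, so faces and barycentric subdivisions of straight simplices are straight. In positive degrees, the trivial simplex counts as zero.

Let $\fg$ be the Lie algebra of vector fields supported in a closed ball $D$. Let $\cC_q=\hat\Lambda^q\fg$ be its completed Chevalley--Eilenberg complex. The formula $I(\omega)=\int_{\Delta^q}\exp\omega$ defines a chain map to $\cC_*$. The invariant $\gv$ is the composite of $I$ with a continuous cocycle on $\cC_{n+1}$, which is the integral over $\R^n$ of a local expression.

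\begin{lem}[Gelfand--Fuks]\label{GF}
We have $H_q(\cC)=0$ for $0<q\leq n$, and $\gv$ identifies $H_{n+1}(\cC)$ with $H_{2n+1}(W_n)$.
\end{lem}

This is the diagonal filtration of \cite{GF}; see \cite[Ch.~2, \S4]{Fu} and \cite{Ha76}. One filters by flatness along the tuples with at most $l$ distinct points. The $l$-th quotient is computed by the compactly supported cohomology of the space of $l$ distinct points in the open ball, with coefficients in $\tilde H_*(W_n)^{\otimes l}$. It therefore contributes only in degrees $\geq l(n+1)$, and the first quotient gives $\tilde H_{*+n}(W_n)$.

\subsection{Families and their homology}
A \emph{weighted set} is a countable set $J$ with a function $w\colon J\to[2,\infty)$ tending to infinity. Families indexed by $J$ are identified when they agree outside a finite set. A family of numbers is
\begin{itemize}
\item \emph{polynomial} if it is $O(w^C)$ for some $C$;
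\item \emph{moderate} if it is $O(w^\delta)$ for every $\delta>0$;
\item \emph{negligible} if it is $O(w^{-m})$ for every $m$.
\end{itemize}
In a Fr\'echet space these terms refer to every seminorm. We write $\delta\ll\rho$ if $\delta\rho^{-m}$ is negligible for all $m$. Given countably many negligible families, a diagonal argument produces a negligible $\rho>0$, with $\log\rho$ moderate, such that all of them are $\ll\rho$.

Put $|g|_r=\|g-\id\|_{C^r}$. We use the standard estimate
\begin{equation}\label{prod}
|g_1\cdots g_m|_r\leq C_r\sum|g_i|_r\qquad\text{when }\sum|g_i|_1\leq\tfrac12,
\end{equation}
and its analogues for inverses and flows. A family of diffeomorphisms is \emph{tiny} if each $|g|_r$ is negligible. It is \emph{small} if, for some $a>0$, each $|g|_r$ is $O(w^{-a})$. Let $N(J)\lhd P(J)$ be the groups of tiny and of small families supported in a ball independent of the index. Put $Q=P/N$.

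We need chains with polynomially many terms. A \emph{list} is a family $L=(L_j)$ of finite sets of polynomial cardinality. It is itself a weighted set, with weight $w_j$ on $L_j$. An \emph{ind-list} is a contravariant functor from lists to sets that turns finite colimits into limits; equivalently, it is a filtered colimit of lists. The functors $N$ and $P$ are ind-lists. So is $Q$, because a polynomially long string of negligible steps is negligible. The same reason applies to all quotients below.

A \emph{module} is an additive contravariant functor on the category whose objects are lists and whose morphisms are integer matrices with polynomial entries. Let $\langle L\rangle$ be the module represented by $L$. The tensor product of modules is determined by $\langle L\rangle\otimes M=M(L\times-)$, so $\langle L\rangle$ is flat. Passing to filtered colimits gives a flat module $\langle X\rangle$ for each ind-list $X$, and $\langle X\times X'\rangle=\langle X\rangle\otimes\langle X'\rangle$.

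For a group $X$ in ind-lists acting on a module $M$, let $\sC(X;M)=\langle X^\bullet\rangle\otimes M$ be the bar complex, with homology $\sH_*(X;M)$. Thus a chain of $\sC(N)$ has polynomially many tiny simplices at each index, whereas a chain of the discrete group $N(J)$ has boundedly many. The complex
\[
\sK=\ker\big(\sC(P)\to\sC(Q)\big)
\]
consists of polynomially long sums of differences of negligibly close small simplices.

\begin{lem}\label{formal}
The Eilenberg--Zilber theorem holds for ind-lists, and inner automorphisms act trivially on $\sH_*$. The \v Cech nerve of a surjection $X\to X'$ resolves $\langle X'\rangle$. An extension of groups has a Hochschild--Serre spectral sequence. In particular there is a spectral sequence
\begin{equation}\label{HS}
E^2_{p,q}=\sH_p(Q;\sH_qN)\quad(q\geq1)\quad\Longrightarrow\quad H_{p+q}(\sK).
\end{equation}
\end{lem}

\begin{proof}
The first two statements are given by finite natural formulas. The third holds because the surjection has a section over each list in $X'$.

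For an extension $X_1\to X_2\to X_3$, use the bisimplicial object $X_3^p\times(X_2^{q+1}/X_1)$. An extra degeneracy identifies its realization with $\mathrm BX_2$. The second factor is the nerve of the action of $X_2$ on $X_3$. Over any list in $X_3$, a lift to $X_2$ retracts this nerve onto $\mathrm BX_1$. Flatness now identifies $E^2$. Deleting the bottom row gives \eqref{HS}.
\end{proof}

\subsection{Sums in thin slabs}
Write points as $(x,y)\in\R^{n-1}\times\R$. Let $\cS(J)\subset N(J)$ consist of the families supported in a slab $|y|\leq\rho_j$, for some negligible $\rho$. We shall deduce Theorem \ref{group} from the following statement about the ordinary homology of this discrete group.

\begin{thm}\label{slab}
For every weighted set $J$, we have $H_k(\cS(J))=0$ for $0<k\leq n$. A class in $H_{n+1}(\cS(J))$ on which $\gv$ vanishes at almost all indices is zero.
\end{thm}

The proof is by induction on $k$. \emph{Fix $k\leq n+1$, assume the theorem in degrees below $k$, and put $H(J)=H_k(\cS(J))$.} By the K\"unneth formula, $H(J\sqcup J')=H(J)\oplus H(J')$.

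\begin{lem}\label{sum}
Let $S$ denote the shift $(Sg)_{j,l}=g_{j,l+1}$.
\begin{enumerate}
\item If $L_j=\{0,\dots,m_j-1\}$ is a list, with the convention $g_{j,m_j}=1$, then $1-S$ is bijective on $H(L)$.
\item Give $J\times\N$ the weight $w_j2^l$. If $c\in H(J\times\N)$ and $Sc=c$, then $c$ vanishes on $J\times\{0\}$.
\item Let $\xi(x)+ay\partial_y$ be a family of vector fields with $a$, $\xi(0)$ and all derivatives of $\xi$ bounded. Its time-one map $b$ acts trivially on $H(J)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cS_\rho$ be the subgroup supported in $|y|\leq\rho_j$ and in a fixed ball. Finitely many classes and relations always come from some $\cS_\rho$. Among the relations we include the K\"unneth relation $(c,c)=(c,0)+(0,c)$. Then $(\alpha\beta)_*c=\alpha_*c+\beta_*c$ for all commuting homomorphisms $\alpha,\beta$ defined on $\cS_\rho$.

Put $\eta=\rho^{1/4}$ and choose a negligible $R$ with $\eta\ll R$. A map that is $\id+O(\eta)$ on bounded sets becomes an element of $\cS(J)$ after it is cut off at $|y|=R$ and outside a large ball.

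For (1) and (2), cut off $T(x,y)=(x,(1-\eta)y+\eta^2)$ in this way. The slabs $T^l\{|y|\leq\rho\}$ are disjoint, since their widths are $2\rho(1-\eta)^l$ and their centers are $\eta^2(1-\eta)^l$ apart. Define
\[
(\Theta g)_{j,i}=\prod_{l\geq0}T^l\,g_{j,i+l}\,T^{-l}.
\]
Conjugation by $T^l$ multiplies $C^r$ norms by at most $(1-\eta)^{-lr}$. In case (1) this factor is bounded. In case (2) it is at most $2^{lr}$, so for $i=0$ the product is smooth and tiny. We have $\Theta g=g\cdot T(\Theta Sg)T^{-1}$, and hence
\[
\Theta c=c+\Theta Sc.
\]
This gives (2) and the injectivity in (1). In case (1) we also have $\Theta S=S\Theta$, which gives surjectivity.

For (3), put $m=\lceil1/\eta\rceil$ and cut off $T=b^{1/m}+(0,\eta^2)$. The first $m+1$ iterates of the slab are disjoint. The homomorphism $\Pi g=\prod_{l<m}T^lgT^{-l}$ satisfies
\[
g\cdot T(\Pi g)T^{-1}=\Pi g\cdot T^mgT^{-m}.
\]
So $c$ equals its conjugate by $T^m$. On the supports, $T^m$ is $b$ followed by a translation of length $O(\eta)$, and that translation acts as an inner automorphism.
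\end{proof}

Define the sum $\Sigma\colon H(L)\to H(J)$ as $(1-S)^{-1}$ followed by restriction to position $0$. It is additive and natural in $J$. Double sums can be interchanged, because the two shifts commute. A class concentrated at one position $i_j$ is $1-S$ applied to the same class repeated at all positions $\leq i_j$, so its sum is that class. Now write $c(\pi i)=\Sigma_l\,1_{l=\pi i}\,c(l)$ for a map $\pi$ of lists, and interchange sums. This shows that $\Sigma$ does not depend on the enumeration and can be computed in stages. Hence $H$ is a module.

\begin{lem}\label{kappa}
We have $\sH_i(\cS)=0$ for $0<i<k$. There is a map of modules $\kappa\colon\sH_kN\to H$, natural in $J$, with the following properties.
\begin{enumerate}
\item It sends a cycle of the discrete group $\cS(J)$ to its own class.
\item It preserves the class in $H_k(\bG)$ at almost every index.
\item It is invariant under $e^X$ whenever $X$ is a bounded family of vector fields, each invariant under some line of translations.
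\end{enumerate}
\end{lem}

\begin{proof}
Given finitely many chains of $\sC(\cS)$, let $L_q$ be the list of nontrivial $q$-simplices occurring in them or as faces. It carries a tautological simplex $\iota_q$ of the discrete group $\cS(L_q)$. We have $\partial\iota_q=\delta\iota_{q-1}$, where $\delta$ is the alternating sum of the pullbacks along faces. By the inductive hypothesis there are chains $h_q$ of $\cS(L_q)$ with
\[
h_0=0,\qquad \partial h_q=\iota_q-\delta h_{q-1}\quad(q<k).
\]
Read index by index, these contract the given chains in degrees below $k$. This proves the first claim.

The class $u=[\iota_k-\delta h_{k-1}]\in H(L_k)$ satisfies $\delta u=0$. Another choice of the $h_q$ changes it by an element of $\delta H(L_{k-1})$. Summing $u$ over the simplices of a cycle therefore defines a map $\kappa\colon\sH_k(\cS)\to H$. For a cycle of $\cS(J)$ the terms in $h$ cancel, which gives (1).

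For a cycle $z$ of $\sC(N)$, choose a negligible $\rho$ such that the size of $z$ is $\ll\rho$. Define $\kappa(z)$ by first conjugating with $(x,y)\mapsto(x,\rho y)$. This map is a product of polynomially many bounded scalings. By Lemma \ref{sum}(3), summed over the list of partial products, the result is independent of $\rho$ and extends the previous definition. Property (2) holds because $\Sigma$ is the ordinary sum at each index, and because conjugation by maps isotopic to the identity acts trivially on $H_k(\bG)$.

Lemma \ref{sum}(3) also shows that $\kappa$ is invariant under bounded flows in the variable $x$. It is invariant under shears $(x,y+f(x))$, since these act as inner automorphisms after squeezing. We may equally compute $\kappa$ by conjugating with $(\rho^2x,\rho y)$, and then the linear shears $(x+ay,y)$ become inner as well. So $\kappa$ is invariant under all bounded families in $\mathrm{GL}^+_n(\R)$. In (3) we may therefore rotate so that $X$ is independent of $y$. Then $e^X$ is a flow in $x$ followed by a shear.
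\end{proof}

\begin{lem}\label{perfect}
If $k\geq2$, then $N(J)$ is perfect for all $J$. Hence $\sH_1N=0$.
\end{lem}

\begin{proof}
Let $g$ have size $\ll\eta$, with $\eta$ negligible. Let $T\in N(J)$ be the translation by $\eta$ in $y$, cut off far from the support of $g$. A partition of unity of period $\eta$ writes $g$ as a product of two tiny elements of the form $\prod_iT^ig_iT^{-i}$. Here the $g_i$ are supported in a single slab near $y=0$ of width less than $\eta$.

Let $g^+$ be the part with $i\geq0$. Put $t_i=g_ig_{i+1}\cdots$ and $t=\prod_{i\geq1}T^it_iT^{-i}$; these are tiny by \eqref{prod}. Then $g^+\,T^{-1}tT=t_0t$. So modulo commutators $g^+$ equals $t_0$, which lies in the perfect group $\cS(J)$. The part with $i<0$ is treated in the same way.
\end{proof}

\subsection{Comparison with the Lie algebra}
Until the end of the proof of Proposition \ref{lazard}, lists and matrices are required to be \emph{moderate}. Lemma \ref{formal} is unaffected. For a Fr\'echet space $E$, let $\bar E$ be the module of moderate families modulo negligible ones. Recall that $\fg$ is isomorphic to the space $\mathsf s$ of rapidly decreasing sequences.

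\begin{lem}\label{abelian}
If $E$ and $E'$ are complemented subspaces of $\mathsf s$, then $\bar E\otimes^{\mathbb L}\bar E'=\overline{E\hat\otimes E'}$. For the additive group $\bar{\mathsf s}$, the map $I$ gives $\sH_q(\bar{\mathsf s})\cong\overline{\hat\Lambda^q\mathsf s}$ for $q>0$.
\end{lem}

\begin{proof}
Up to negligible terms, a moderate family in $\mathsf s$ has moderately many coordinates. Conversely, moderately many moderate coordinates give a moderate family. So $\bar{\mathsf s}$ is $\bar\R$ tensored with the flat module $\operatorname{colim}_d\langle\{1,\dots,d\}\rangle$. For the first claim it is therefore enough to treat $\bar\R$.

Let $B$ be the filtered colimit of the representable modules $\Z[\tau]/\tau^d$. Here $d$ runs over moderate families with $2^{-d}$ negligible, and the transition maps lower $d$. Evaluation at $\tau=\frac12$ gives a sequence
\[
0\to B\xrightarrow{1-2\tau}B\to\bar\R\to0.
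\]
It is exact, and it stays exact when $B$ is replaced by $B\otimes\bar\R$. Indeed, the unique solution of $(1-2\tau)g=f$ is
\[
g_l=\sum_{i\leq l}2^{l-i}f_i=2^l\Big(f(\tfrac12)-\sum_{i>l}2^{-i}f_i\Big),
\]
and $d$ can be lowered until $2^d$ times a given negligible family is negligible. Thus $\bar\R\otimes^{\mathbb L}\bar\R=\bar\R$.

For the additive group $F=\langle L\rangle$ we have $\sH_q(F)=\Lambda^qF$. To see this, compare the bar resolution of $\Z^d$ with the cubical chains of $\R^d$. Contracting one coordinate at a time sends a cube at $\ell^1$-distance $t$ from the origin to at most $t$ cubes. So the usual inductive formulas give comparison maps and homotopies that are polynomially bounded in each degree. The identification is induced by the Pontryagin product. It is therefore natural, and it passes to filtered colimits.

After tensoring with $\mathbb Q$, the resolution above presents $\bar{\mathsf s}$ as $F_0/F_1$, where $F_0$ and $F_1$ are rational and are filtered colimits of representables. Let $F_\bullet$ be the \v Cech nerve of $F_0\to\bar{\mathsf s}$. It gives a spectral sequence $H_p(\Lambda^qF_\bullet)\Rightarrow\sH_{p+q}(\bar{\mathsf s})$. The complex $\Lambda^qF_\bullet$ is the alternating summand of the derived $q$-th tensor power of $\bar{\mathsf s}$. The first claim now finishes the proof.
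\end{proof}

Let $\fn$ be a bounded family of dg Lie algebra structures on a finite sum of copies of $\fg$, placed in homological degrees $0$ and $1$. Let $Y(\fn)$ be the simplicial ind-list of moderate Maurer--Cartan forms on simplices, all taken modulo negligible families. Let $\bar\cC(\fn)$ be the corresponding Chevalley--Eilenberg complex, with the unit module in degree zero. We write $\mathsf F(\fn)$ for the cone of
\[
I\colon\langle Y(\fn)\rangle\to\bar\cC(\fn).
\]
Put $\epsilon=1/w$, and let $\fg^\epsilon$ be $\fg$ with its bracket multiplied by $\epsilon$. Multiplication by $\epsilon$ identifies $Y(\fg^\epsilon)$ with the $\fg$-valued forms of size $\epsilon$ times a moderate factor that are flat up to negligible terms.

\begin{prop}\label{lazard}
The complex $\mathsf F(\fg^\epsilon)$ is acyclic.
\end{prop}

\begin{proof}
We first treat a central extension $\fa\to\fn\to\fn'$ with $\mathsf F(\fa)$ acyclic. We claim that $\mathsf F(\fn)$ is acyclic if and only if $\mathsf F(\fn')$ is.

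By the Poincar\'e lemma, $Y(\fn)\to Y(\fn')$ is onto. Its \v Cech nerve is $Y(\fa^\bullet\oplus\fn)$. The same simplicial object resolves $\bar\cC(\fn')$, since the extension splits linearly. So $\mathsf F(\fn')$ is the realization of $\mathsf F(\fa^\bullet\oplus\fn)$. The map $I$ takes shuffle products to products. By Lemma \ref{abelian},
\[
\mathsf F(\fa^p\oplus\fn)\simeq\langle Y(\fa)\rangle^{\otimes p}\otimes\mathsf F(\fn).
\]
As $Y(\fa)$ is connected, the lowest nonzero homology of $\mathsf F(\fn)$ survives to $\mathsf F(\fn')$. This proves the claim.

Let $\fa$ be one abelian copy of $\fg$. If it lies in degree $0$, then $Y(\fa)$ is linearly homotopy equivalent to $\mathrm B\bar\fg$, and Lemma \ref{abelian} shows that $\mathsf F(\fa)$ is acyclic. The case of degree $1$ follows by applying the claim to the cone of the identity of $\fg$. By induction along a central series, $\mathsf F(\fn_m)$ is acyclic for
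\[
\fn_m=\fg\otimes t\,\R[t,\xi]/(t^m),\qquad |\xi|=1,\quad d\xi=t-\epsilon.
\]

There is an $L_\infty$-morphism $\fg^\epsilon\to\fn_m$ given on Maurer--Cartan forms by
\[
\beta\mapsto t\beta-\tfrac12\,\xi t\,[\beta,\beta].
\]
It induces a map $\mathsf F(\fg^\epsilon)\to\mathsf F(\fn_m)$. The substitution $\xi\mapsto0$, $t^i\mapsto\epsilon^{i-1}$ is a left inverse, and it respects differentials and brackets modulo $\epsilon^{m-1}$. Hence, for each $m$, a cycle of $\mathsf F(\fg^\epsilon)$ bounds a moderate chain up to errors $O(\epsilon^{m-2})$. Letting $m$ tend to infinity slowly with $w$ gives a primitive.
\end{proof}

We return to polynomial lists. Holonomy along the edges maps $Y(\fg^\epsilon)$ to the nerve of $Q$.

\begin{prop}\label{telescope}
Let $K$ be a connected oriented pseudomanifold of dimension $k$. Let $\omega$ be a negligible family of piecewise smooth flat $\fg$-valued forms on $K$, with $\gv(\omega)=0$ if $k=n+1$. Give $J\times\N$ the weight $w_j2^l$. Then there is a cycle $z\in\sK_k(J\times\N)$ such that $z-Sz$ is a boundary in $\sK$, and $z$ restricts on $J\times\{0\}$ to the holonomy cycle of $\omega$.

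For a single such form, of any size, there is a cycle in $\sK_k(\N)$ whose $l$-th term is homologous to $\omega$ in $\bG$ for all large $l$.
\end{prop}

\begin{proof}
We first solve, with $\beta_0=0$, the equations
\[
\partial\beta_q\pm d\beta_{q-1}=\omega^q/q!,\qquad\beta_q\in\Omega^q(K;\cC_{q+1}).
\]
Smooth forms lift along surjections of Fr\'echet spaces. By Lemma \ref{GF}, the only obstruction occurs for $q=k=n+1$. It is a top-degree form with values in $H_{n+1}(\cC)$ and with integral $\gv(\omega)=0$. It is therefore exact, and we remove it by changing $\beta_{k-1}$. By the open mapping theorem we may take $\beta$ negligible when $\omega$ is.

Triangulate $X=K\times[0,\infty)$ in the standard way, so that $K\times\{l\}$ is the $l$-th barycentric subdivision. There are $O(C^l)$ simplices at level $l$, and their images in $K$ have diameter $O(\theta^l)$, where $\theta=k/(k+1)$. Pull back $\omega$ and $\beta$ to $X$. Use the simplices of $X$, together with $J$, as the index set, and put
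\[
\epsilon=(\theta^l/w_j)^{1/(k+1)}.
\]
For a single form, omit $w_j$. By Stokes' theorem, $\sigma\mapsto(\omega|_\sigma,\int_\sigma\beta)$ is a chain map from the chains of $X$ to a shift of $\mathsf F(\fg^\epsilon)$. Proposition \ref{lazard} gives a null-homotopy, by induction on the dimension. If $\omega$ is negligible, we can take it to be zero on $K\times\{0\}$.

Apply holonomy to the first component of the null-homotopy and choose representatives. We obtain moderate sums $h\sigma$ of small simplices for which
\[
R\sigma=\mathrm{hol}(\sigma)-\partial h\sigma-h\partial\sigma
\]
is a moderate sum of negligible differences. The map $R$ is a chain map. Put $z_l=R(K\times\{l\})$. Then $z_l-z_{l+1}$ is the boundary of $\pm R(K\times[l,l+1])$. Both $z$ and this chain lie in $\sK$, since the number of simplices at level $l$ is polynomial in $2^l$.
\end{proof}

\subsection{Plane waves}
We now study the spectral sequence \eqref{HS}. Let $\tilde Q$ be the group of families of diffeomorphisms of $\R^n$ that are small on every ball, modulo those that are tiny on every ball. It contains $Q$ as a normal subgroup. It acts on $\sH_qN$, because a tiny element acts on any given cycle as an inner automorphism.

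Fix a lattice $\ell\Z^n$. Let $Q^{\mathrm{per}}$ be the group of small periodic families modulo tiny ones. For a proper subspace $V\subsetneq\R^n$, let $Q_V$ be the subgroup of elements that commute with the translations along $V^\perp$. These are the elements whose frequencies lie in $V$. For a $\tilde Q$-module $M$, put
\[
\sR(M)=\mathrm{Cone}\Big(\hocolim_{V\subsetneq\R^n}\sC(Q_V;M)\to\sC(Q^{\mathrm{per}};M)\Big).
\]
A \emph{cell} of $\sR$ is either a bar simplex, or a flag $V_0\subset\dots\subset V_r$ together with a bar simplex of $Q_{V_0}$. Call a cell \emph{of type} $(\mu,\epsilon)$ if its entries are flows $e^X$ of trigonometric polynomials of degree at most $\mu$ and size at most $\epsilon$.

\begin{lem}\label{waves}
For each $m$ there is a constant $C$ with the following property whenever $C\mu^C\epsilon\leq1$. There is an operator $u$ of degree one on cells of type $(\mu,\epsilon)$ and degree at most $n-1$, and an operator $\pi$ on those of degree $n$. Both are linear over the group ring, and
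\[
\partial u+u\partial=1,\qquad \pi=1-u\partial,\qquad\partial\pi=0
\]
up to differences of cells at distance $O(\mu^C\epsilon^m)$.

Each operator sends a cell to a sum of at most $C\mu^C$ translates of cells. The new entries and the translating elements are of type $(C\mu,C\mu^C\epsilon)$. They depend on the old entries with Lipschitz constant at most $C\mu^C$.
\end{lem}

\begin{proof}
Let $\mathfrak f$ be a graded real Lie algebra, nilpotent of class $m$, on which the torus $\R^n/\ell\Z^n$ acts with $d$ distinct frequencies. Put $F=\exp\mathfrak f$, and define $F_V$ as above. Exponential coordinates exhibit $\mathrm BF_V$, naturally in $V$, as an iterated twisted product of the nerves of the abelian layers $\bigoplus_{\pm\lambda\in V}A_{i,\lambda}$, for $i\leq m$.

Apply the Eilenberg--Zilber theorem to the sums over $\lambda$. Then apply its twisted form \cite{Sh} to the $m$ extensions and to the coefficients $\Z F$. This retracts $C_*(F_V;\Z F)$, naturally in $V$, onto a twisted tensor product $\mathcal P_V$ of $\Z F$ with the normalized complexes $C_*(A_{i,\lambda})$, $\lambda\in V$. In each degree the operators are sums of $O(d^C)$ terms, each a bounded composite of group operations and coordinate projections.

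A basis element $e$ of degree $p$ has at most $p$ nontrivial factors. So the span $V(e)$ of their frequencies has dimension at most $p$, and $e$ lies in $\mathcal P_V$ exactly when $V\supset V(e)$. For $p\leq n-1$, the poset of these proper subspaces $V$ is a cone with apex $V(e)$. Coning off, by induction on $p$, contracts the analogue of $\sR$ for $F$ in degrees at most $n-1$. The contraction has polynomially many terms.

Now use acyclic models. For a cell of degree $q$, let $\mathfrak f$ be the free nilpotent Lie algebra on the Fourier components of its entries, allowing frequencies up to $m^{n-q}\mu$. Passing to a face multiplies frequencies by at most $m$. So we can define $u$ inductively on the universal cell $\iota$, by contracting the cycle $\iota-u\partial\iota$. In degree $n$ that cycle is $\pi\iota$. Finally, substitute the actual Fourier components. The truncated Campbell--Hausdorff formula is correct up to $O(\mu^C\epsilon^m)$, which gives the assertions.
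\end{proof}

Modulo tiny elements, every small periodic family is of type $(\mu,w^{-a})$ with $\mu$ moderate. This follows by truncating its Fourier series and its formal logarithm. Let $m$ tend to infinity slowly with $w$ in Lemma \ref{waves}. Then the errors are negligible and the numbers of terms are moderate. We conclude:
\begin{equation}\label{Rconn}
\text{$\sR(M)$ is acyclic in degrees $\leq n-1$, and every $n$-cycle is a sum of terms $\pi(\text{cell})\otimes v$.}
\end{equation}

\begin{prop}\label{vanish}
Let $0<q<k$ and $M=\sH_qN$. Then $\sH_p(Q;M)=0$ for $p\leq n-1$. For each lattice there is a map $H_n\sR(M)\to\sH_n(Q;M)$, natural in $J$, and every class lies in the image for some lattice.
\end{prop}

\begin{proof}
\emph{Squeezing.} Let $\Lambda_V$ be the group of small families of linear maps that fix $V$ pointwise and preserve $V^\perp$. It normalizes $Q_W$ for $W\subset V$. We claim that $\sC(Q_W\rtimes\Lambda_V;M)$ is acyclic.

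Let $\phi\in\Lambda_V$ be the scalar $1-1/w$ on $V^\perp$. Given a cycle $c$, choose a negligible $\rho$ such that all tiny or negligible quantities used to represent $c$, and to verify $\partial c=0$, are $\ll\rho$. Put $m=\lceil w\log(1/\rho)\rceil$, a polynomial number. Conjugation by $\phi^i$ commutes with $\Lambda_V$ and keeps $Q_W$ uniformly small. For $i\leq m$ it keeps the coefficients of $c$ tiny. So the cycles $\phi^ic$ form a list, and the sum of the conjugation homotopies shows that $c$ is homologous to $\phi^mc$. The coefficients of $\phi^mc$ are represented in a rotated copy of $\cS$. They vanish by Lemma \ref{kappa}, which proves the claim.

Order the pairs $W\subset V$ of proper subspaces by reverse inclusion of intervals. The groups $Q_W\rtimes\Lambda_V$ increase along this poset. Edgewise subdivision of flags gives a factorization
\[
\hocolim_V\sC(Q_V;M)\to\hocolim_{W\subset V}\sC(Q_W\rtimes\Lambda_V;M)\to\sC(\tilde Q;M).
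\]
The middle term is acyclic. So $\sH_p(Q^{\mathrm{per}};M)\to\sH_p(\tilde Q;M)$ factors naturally through $H_p\sR(M)$.

\emph{Locality.} Suppose that $\sH_i(Q;M)=0$ for $i<p$. On any given cycle, an element of $\tilde Q$ acts like a compactly supported one. Thus $\tilde Q/Q$ acts trivially on $\sH_p(Q;M)$, and the Hochschild--Serre spectral sequence gives
\[
\sH_p(Q;M)\cong\sH_p(\tilde Q;M).
\]
We claim that every class $c$ in this group comes from some $Q^{\mathrm{per}}$. Represent $c$ with supports in a ball $D$, and let $Q_D$ be the subgroup supported there. By the K\"unneth formula, the diagonal image of $c$ in $\sH_p(Q\times Q_D;M)$ equals its image under the inclusion of the first factor. The homology between them is supported in a larger ball $D'$.

Take a lattice so coarse that the nontrivial translates of $D$ are disjoint from each other and from $D'$. Let the second factor act simultaneously on all these translates. It then commutes with the first factor and acts trivially on the coefficients. Under the resulting map to $\tilde Q$, the diagonal becomes periodization. So $c$ equals the class of its periodization.

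The proposition follows from \eqref{Rconn}, by induction on $p$.
\end{proof}

Apply \eqref{Rconn} in degrees $0$ and $1$ to $M=\sH_kN$. It shows that the coinvariants under $Q^{\mathrm{per}}$ are the coinvariants under the subgroups $Q_V$. An element of $Q$ acts on a given cycle as a periodization of it does. By Lemma \ref{kappa}(3), $\kappa$ therefore factors through $\sH_0(Q;\sH_kN)$.

Lemma \ref{perfect} and Proposition \ref{vanish} now reduce \eqref{HS} to
\begin{equation}\label{low}
\sH_0(Q;\sH_kN)\cong H_k(\sK)\qquad(k\leq n).
\end{equation}
For $k=n+1$ they give $H_n(\sK)=0$ and an exact sequence
\begin{equation}\label{crit}
\sH_n(Q;\sH_2N)\xrightarrow{\ d\ }\sH_0(Q;\sH_{n+1}N)\to H_{n+1}(\sK)\to0.
\end{equation}

\subsection{The critical degree}
We shall prove that $\kappa d=0$. The plan is to extend each class in the source of $d$ to a shift-invariant class over $J\times\N$. We start with its coefficients.

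\begin{prop}\label{newton}
Every $2$-cycle $v$ of the discrete group $N(J)$ is the boundary of a family of infinite chains $\sum_{a\geq1}\pm\sigma_{j,a}$ whose simplices are tiny for the weight $w_j+a$ and have uniformly bounded supports.
\end{prop}

\begin{proof}
Represent $v$ by a relation $\prod_{l\leq t}[u_l,v_l]=1$. Write $u\wedge v$ for the commutator of lifts to a central extension. Words in these symbols define $2$-chains. We use the identities
\begin{gather*}
uu'\wedge v={}^u(u'\wedge v)\,(u\wedge v),\qquad (u\wedge v)(v\wedge u)=1,\\
{}^g(u\wedge v)=(g\wedge[u,v])\,(u\wedge v),\\
([u,v]\wedge{}^vg)\,([v,g]\wedge{}^gu)\,([g,u]\wedge{}^uv)=1.
\end{gather*}
They hold in every central extension. So each use changes the cycle by the boundary of a chain whose entries are products of consecutive letters, and whose length is at most proportional to that of the word.

\emph{The iterative step.} Suppose the entries satisfy $|\cdot|_0\leq\epsilon$ and $1+|\cdot|_r\leq B_r$. Below, $c$ and $C$ denote constants depending only on $n$. Put $b=4c+9$. Choose $\gamma$ small and then $r_0$ large. Assume that $\epsilon$ is small, that $t\leq\epsilon^{-\gamma}$, and that $B_{r_0}\leq\epsilon^{-b}$.

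To smooth a field at scale $1/\mu$, convolve it with a Schwartz kernel whose higher moments vanish. Then cut it off in the $1/\mu$-neighborhood of the ball containing the supports. Let $\mu\geq\log(1/\epsilon)$ be the least integer for which this changes every $u_l-\id$ and $v_l-\id$ by at most $\epsilon^2$. Call the smoothed fields $X_l$ and $Y_l$. Then
\begin{equation}\label{mu}
\mu^r\leq C_rB_r\epsilon^{-2}\qquad\text{for all }r.
\end{equation}
Let $\lambda$ denote any quantity bounded by $\mu^C\epsilon^{-o(1)}$. We shall produce a homologous relation with $t\lambda$ symbols of size at most $\epsilon^{5/4}$. Its supports will be larger by at most $C/\mu$, and it will satisfy
\begin{equation}\label{high}
B'_r\leq C_r\,\epsilon^{-c}(B_r+\mu^r)\qquad\text{for all }r.
\end{equation}

Say that a map or a field has \emph{order} $a$ if its sup norm is at most $\epsilon^{a-C\gamma}$. Everything we construct will satisfy \eqref{high}. By interpolation, its $C^3$ norm then has the same order. Call a symbol with entries of orders $a,a'\geq\frac23$ \emph{principal} if $a+a'\geq2$, and an \emph{error} if $a+a'\geq\frac83$. We compute modulo errors, moving each new error to the right end of the word by one conjugation.

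A commutator has order $a+a'$. So modulo errors, principal symbols are invariant under conjugation, commute with each other, and are bimultiplicative. Put $\{X,Y\}=e^X\wedge e^Y$. The maps $e^{X+X'}$ and $e^Xe^{X'}$ differ by an element of order $2a$, so $\{X,Y\}$ is biadditive. A factor $2$ can therefore be moved from one entry to the other. By binary expansion, so can a real scalar, in $O(\log^2\epsilon)$ steps. For $X,Y,Z$ of order $\frac23$, the last identity above gives
\[
\{[X,Y],Z\}\,\{[Y,Z],X\}\,\{[Z,X],Y\}\equiv1.
\]

The given relation is congruent to $\prod\{X_l,Y_l\}$. The chain $\xi=\sum X_l\wedge Y_l$ has order $2$, and $\partial\xi$ has order $3$. We fill $\xi$ locally. Dilate by $\mu$ and take a partition of unity $(\psi_\alpha)$ consisting of lattice translates of one function. The formula
\[
2f\partial_i=[\partial_i,x_if\partial_i]-[x_i\partial_i,f\partial_i],
\]
centered and cut off near each $\psi_\alpha$, defines a local right inverse $A\colon\cC_1\to\cC_2$ of $\partial$ that is bounded in $C^0$.

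Split $\xi$ into the pieces $\xi_{\alpha\alpha'}$ defined by $\psi_\alpha\otimes\psi_{\alpha'}$. If $\alpha$ and $\alpha'$ are far apart, applying $A$ to one factor fills the piece. Otherwise $\xi_{\alpha\alpha'}-A\partial\xi_{\alpha\alpha'}$ is a cycle supported in a ball of fixed radius. After division by $t\epsilon^2\mu^C$, these cycles lie in a fixed bounded set, up to translation. By Lemma \ref{GF} they have primitives in a fixed bounded set, since compact sets lift along surjections of Fr\'echet spaces. Expand the primitives in local Fourier series, and truncate at frequency $\epsilon^{-o(1)}$. Undoing the dilation, we find that $\xi$ is, up to order $3$, the boundary of a sum of $\lambda$ terms $X\wedge Y\wedge Z$ with entries of order $\frac23$.

Insert the corresponding Jacobi relations, and rescale so that all entries have order $1$. Using antisymmetry, we reach a product of symbols $\{X'_l,Y'_l\}$ for which $\sum X'_l\otimes Y'_l$ has order $3$. Expand the $X'_l$, up to order $2$, in $\lambda$ local Fourier modes, and collect terms by bilinearity. Each mode is then paired with a field of order $2$. So the original relation has become a product of errors. We have used the rules $t\lambda$ times.

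It remains to balance an error $u\wedge v$ in which $u$ has order $a<\frac43$. Write $u=e^Xu'$ with $X=u-\id$. Then $u'$ has order $2a\geq\frac43$, so we only need to treat $e^X\wedge v$. For $s=e^{X/2}$, the identities show that $s^2\wedge v$ and $s\wedge({}^sv\,v)$ differ by the symbol ${}^sv\wedge[s,v]$. Repeat this halving $m$ times, where $2^m\approx\epsilon^{a-4/3}$. The second entry becomes a product of $2^m$ conjugates of $v$, and so it has order $\frac43$. Now all entries have order $\frac43$, hence size at most $\epsilon^{5/4}$.

Each new entry is obtained from the old entries and from flows of fields of frequency $\mu\epsilon^{-o(1)}$ by a bounded number of rounds. A round consists of taking flows, inverses, and products of at most $\epsilon^{-1}$ factors of small total $C^1$ size. So \eqref{high} follows from \eqref{prod}.

\emph{Iteration.} By \eqref{mu} and \eqref{high}, $B'_r\leq C_r\epsilon^{-c-2}B_r$. Our choices of $b$ and $r_0$ therefore reproduce the hypotheses with $\epsilon^{5/4}$ in place of $\epsilon$. Start from a negligible $\epsilon_0$ that bounds the given entries, and put $\epsilon_{i+1}=\epsilon_i^{5/4}$. At stage $i$ we get $B_r\leq C_r'\epsilon_i^{-b}$ for every $r$. By \eqref{mu}, $\mu_i$ is $\epsilon_i^{-o(1)}$, and hence so is the number of symbols. By interpolation, the $i$-th homology consists of $\epsilon_i^{-o(1)}$ simplices of size $O(\epsilon_i^{1/2})$ in every $C^r$ norm. The supports stay bounded because $\sum1/\mu_i$ converges. The sum of these homologies is the required chain.
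\end{proof}

\begin{prop}\label{borderline}
For $k=n+1$, the composite $\kappa d$ in \eqref{crit} is zero.
\end{prop}

\begin{proof}
By Proposition \ref{vanish} and \eqref{Rconn}, a class in the source of $d$ is a sum, over a list, of images of cycles $y\otimes v$ with $y=\pi(\text{cell})$. By Lemma \ref{perfect} we may take $v$ to be a $2$-cycle of the discrete group. Replacing $J$ by the list, we only need to treat one such term.

Give $J\times\N$ the weight $w_l=w_j^{2^l}$. We shall extend $v$ and $y$ over $J\times\N$, so that each is homologous to its shift. Then $\kappa d$ of the class of $y\otimes v$ is shift-invariant. By Lemma \ref{sum}(2) it vanishes on $J\times\{0\}$, as required.

For $v$, use Proposition \ref{newton}. Put $v_0=v$ and
\[
v_l=v-\partial\sum_{a<w_l}\pm\sigma_{j,a}\qquad(l\geq1).
\]
This cycle has polynomially many simplices. It is tiny for the weight $w_l$, because it is also the boundary of the tail. The difference $v_l-v_{l+1}$ bounds a chain of the same kind.

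We define $y_l$ recursively, as a sum of translates of cells by periodic diffeomorphisms. Its entries will be small for the weight $w_l$, and analytic in a strip of width $1/\mu_l$. Start with $y_0=y$ and a moderate $\mu_0$, and put
\[
\mu_{l+1}=\mu_l\log^5w_{l+1}.
\]
Since $l=O(\log\log w_l)$, the family $\mu_l$ is moderate. Choose the parameter $m$ of Lemma \ref{waves} to tend to infinity so slowly that its constant satisfies $C\leq\log w_l$ and that $C\mu_l^C$ is moderate. Pass from $y_l$ to $y_{l+1}$ in three steps.
\begin{enumerate}
\item Subdivide the straight simplices barycentrically until the entries have size at most $1/w_{l+1}$. This respects the subgroups $Q_V$.
\item Truncate Fourier series and formal logarithms, so as to replace the entries by flows of trigonometric polynomials of degree at most $\mu_l\log^3w_{l+1}$. By analyticity the change is negligible, with a bound that depends only on the weight.
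\item Apply $\pi$ to every cell.
\end{enumerate}
The new entries have size at most $w_{l+1}^{-1/2}$ and are analytic in the strip of width $1/\mu_{l+1}$. The translating elements stay bounded in every $C^r$ norm by \eqref{prod}, so they act on $\sH_2N$. Each step multiplies the number of terms by $w_{l+1}^{C'}$, for a fixed $C'$. Since $w_{l+1}=w_l^2$, the total number remains polynomial.

The boundary of $y_{l+1}$ is a sum of negligible differences. The bound on these comes from $\partial\pi=0$ alone, so it does not deteriorate with $l$. Thus $(y_l)$ is a cycle modulo negligible differences. Step (1) changes it by a boundary, and step (2) changes it by negligible differences. Step (3) changes it by $u$ applied to its boundary. That is again a sum of negligible differences, because $u$ is Lipschitz with a moderate constant. So $(y_l)$ is homologous to its shift.
\end{proof}

\subsection{Proof of the main theorem}
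By \eqref{low}, \eqref{crit} and Proposition \ref{borderline}, the map $\sH_kN\to H_k(\sK)$ is onto, and $\kappa$ descends to a natural map
\[
\kappa\colon H_k(\sK)\to H.
\]
It still preserves the class in $H_k(\bG)$ at almost every index.

\begin{proof}[Proof of Theorem \ref{slab}]
Let $c\in H(J)$, with $\gv(c)=0$ if $k=n+1$. Represent $c$ by a flat $\cS(J)$-bundle over a connected oriented pseudomanifold. Its straight simplices define a negligible family of flat forms. Let $z$ be the cycle given by Proposition \ref{telescope}. The class $\kappa(z)\in H(J\times\N)$ is shift-invariant, and by Lemma \ref{kappa}(1) it restricts to $c$ on $J\times\{0\}$. So $c=0$ by Lemma \ref{sum}(2). This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{group}]
Let $c\in H_k(\bG)$, with $\gv(c)=0$ if $k=n+1$. The second part of Proposition \ref{telescope} gives a cycle $z\in\sK_k(\N)$ whose terms eventually represent $c$. The class $\kappa(z)$ also represents $c$ at almost every index. It is zero by Theorem \ref{slab}, so $c=0$.

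It remains to show that $\gv$ is onto for $k=n+1$. Let $\zeta\in\cC_k$ be a cycle, and give $\N$ the weight $2^l$. Proposition \ref{lazard}, followed by holonomy, gives chains $(c_l)$ and $(v_l)$ in $\sC(P)$ such that
\[
(\partial c_l)\in\sK,\qquad(c_l-2^kc_{l+1}-\partial v_l)\in\sK,
\]
and such that $\gv(c_l)-2^{-kl}\gv(\zeta)$ is negligible. For the last point we use the convex homotopy from an almost flat simplex to the straight simplex with the same vertices.

Since $H_n(\sK)=0$, there is a chain $(c'_l)$ in $\sK$ with $\partial c'_l=2^{kl}\partial c_l$. The chains $a_l=2^{kl}c_l-c'_l$ are then genuine cycles, and $\gv(a_l)$ converges to $\gv(\zeta)$. The family $a_l-a_{l+1}$ is homologous to a cycle of $\sK$. Applying $\kappa$, we represent it for $l\geq l_0$ by a cycle of the discrete group $\cS(\N)$.

Conjugate the $l$-th term of this cycle by the $l$-th power of a fixed affine contraction, chosen so that the supports become disjoint, and multiply the terms together. For $l_0$ large this is a cycle of smooth simplices near the identity. As $\gv$ is given by a local formula, its value on this cycle is
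\[
\sum_{l\geq l_0}\big(\gv(a_l)-\gv(a_{l+1})\big)=\gv(a_{l_0})-\gv(\zeta).
\]
So $\gv(\zeta)$ lies in the image, and Lemma \ref{GF} finishes the proof.
\end{proof}

\subsection{Plane fields and diffeomorphism groups made discrete}
The secondary classes are unchanged by a constant change of frame. By Theorem \ref{main}, $\pi_1\mathrm{BGL}_n(\R)$ therefore acts trivially on $\pi_{2n+1}(\BG_n)$.

\begin{proof}[Proof of Corollary \ref{plane}]
Over a complex $X$ of dimension at most $2n+2$, the only obstruction to lifting a bundle through $\nu$ lies in $H^{2n+2}(X;\R^{p(n+1)-1})$. Its components are the transgressions of the secondary classes of degree $2n+1$. The class indexed by a monomial in $c_1,\dots,c_n$ transgresses to the Chern--Weil class of that monomial. This is a nonzero multiple of a Pontryagin monomial when all the indices are even, and it is zero otherwise. So the bundle lifts exactly under the stated condition. By Thurston's theorem \cite{Th74b}, a plane field of codimension at least two is homotopic to a foliation if and only if its normal bundle lifts.
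\end{proof}

\begin{proof}[Proof of Corollary \ref{conc}]
By Theorem \ref{main}, the secondary classes define a $(2n+2)$-connected map $\BG_n\to K(\R^{p(n+1)-1},2n+1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{diff}]
By the Mather--Thurston theorem, $\overline{\mathrm{BDiff}}(M)$ has the homology of the space of lifts of the tangent bundle of $M$ through $\nu$. By Theorem \ref{main}, that space is $n$-connected and has $\pi_{n+1}=H^n(M;\R^{p(n+1)-1})$. This gives (1).

The equivariant form of the theorem \cite{Na17,Me} identifies the homology, and hence the bordism, of $\mathrm{BDiff}^\delta(M)$ with that of the homotopy quotient of the space of lifts by $\Diff(M)$. In (2), the total space of the bundle has dimension at most $2n+2$. So its vertical tangent bundle lifts, by the proof of Corollary \ref{plane}. The classifying map of the bundle therefore factors through the homotopy quotient, and (2) follows.
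\end{proof}

\begin{thebibliography}{Th74b}

\bibitem[AC]{AC} B.~Abadie and G.~Corti\~nas, Homotopy invariance through small stabilizations, arXiv:1212.5901.

\bibitem[AL]{AL} E.~Anders\'en and L.~Lempert, On the group of holomorphic automorphisms of $\mathbb C^n$, \emph{Invent. Math.} 110 (1992).

\bibitem[BH]{BH} R.~Bott and A.~Haefliger, On characteristic classes of $\Gamma$-foliations, \emph{Bull. Amer. Math. Soc.} 78 (1972).

\bibitem[CS]{CS} D.~Clausen and P.~Scholze, \emph{Lectures on analytic geometry} (2019) and \emph{Analytic stacks} (2023), lecture courses.

\bibitem[Fu]{Fu} D.~B.~Fuks, \emph{Cohomology of infinite-dimensional Lie algebras}, Consultants Bureau, 1986.

\bibitem[GF]{GF} I.~M.~Gelfand and D.~B.~Fuks, Cohomologies of the Lie algebra of tangent vector fields of a smooth manifold, \emph{Funct. Anal. Appl.} 3 (1969).

\bibitem[Ha71]{Ha71} A.~Haefliger, Homotopy and integrability, in \emph{Manifolds--Amsterdam 1970}, Springer, 1971.

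\bibitem[Ha76]{Ha76} A.~Haefliger, Sur la cohomologie de l'alg\`ebre de Lie des champs de vecteurs, \emph{Ann. Sci. \'Ecole Norm. Sup.} (4) 9 (1976).

\bibitem[He]{He} J.~Heitsch, Independent variation of secondary classes, \emph{Ann. of Math.} 108 (1978).

\bibitem[Hu]{Hu} S.~Hurder, Dual homotopy invariants of $G$-foliations, \emph{Topology} 20 (1981).

\bibitem[KM]{KM} D.~Kotschick and S.~Morita, Signatures of foliated surface bundles and the symplectomorphism groups of surfaces, \emph{Topology} 44 (2005).

\bibitem[La]{La} M.~Lazard, Groupes analytiques $p$-adiques, \emph{Publ. Math. IH\'ES} 26 (1965).

\bibitem[Ma71]{Ma71} J.~Mather, The vanishing of the homology of certain groups of homeomorphisms, \emph{Topology} 10 (1971).

\bibitem[Ma74]{Ma74} J.~Mather, Commutators of diffeomorphisms, \emph{Comment. Math. Helv.} 49 (1974).

\bibitem[Ma11]{Ma11} J.~Mather, On the homology of Haefliger's classifying space, in \emph{Differential Topology}, Springer, 2011.

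\bibitem[Me]{Me} G.~Meigniez, Quasicomplementary foliations and the Mather--Thurston theorem, \emph{Geom. Topol.} 25 (2021).

\bibitem[Na17]{Na17} S.~Nariman, Homological stability and stable moduli of flat manifold bundles, arXiv:1406.6416.

\bibitem[Na22]{Na22} S.~Nariman, PL homeomorphisms of surfaces and codimension 2 PL foliations, arXiv:2207.04936.

\bibitem[No]{No} K.~Nomizu, On the cohomology of compact homogeneous spaces of nilpotent Lie groups, \emph{Ann. of Math.} 59 (1954).

\bibitem[Ra]{Ra} O.~H.~Rasmussen, Continuous variation of foliations in codimension two, \emph{Topology} 19 (1980).

\bibitem[Se]{Se} F.~Sergeraert, Feuilletages et diff\'eomorphismes infiniment tangents \`a l'identit\'e, \emph{Invent. Math.} 39 (1977).

\bibitem[Sh]{Sh} W.~Shih, Homologie des espaces fibr\'es, \emph{Publ. Math. IH\'ES} 13 (1962).

\bibitem[Th74a]{Th74a} W.~Thurston, Foliations and groups of diffeomorphisms, \emph{Bull. Amer. Math. Soc.} 80 (1974).

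\bibitem[Th74b]{Th74b} W.~Thurston, The theory of foliations of codimension greater than one, \emph{Comment. Math. Helv.} 49 (1974).

\bibitem[Ts81]{Ts81} T.~Tsuboi, On 2-cycles of $B\mathrm{Diff}(S^1)$ which are represented by foliated $S^1$-bundles over $T^2$, \emph{Ann. Inst. Fourier} 31 (1981).

\bibitem[Ts89]{Ts89} T.~Tsuboi, On the foliated products of class $C^1$, \emph{Ann. of Math.} 130 (1989).

\end{thebibliography}
\end{document}
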